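\documentclass[11pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Functionals of eigenvalues without gap assumption]{Functionals of eigenvalues in a conformal class: compactness without gap assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact surface other than the sphere or the disk, every conformal class contains a metric whose first $m$ renormalized Laplace (or Steklov) eigenvalues are all larger than those of a given metric on the sphere (or the disk). This proves the conjecture that the first conformal Steklov eigenvalue exceeds $2\pi$, and gives a smooth maximizer in every conformal class. It also removes the gap assumption from Petrides' convergence theorem for functionals of eigenvalues. We show in addition that a minimizing sequence forms exactly as many bubbles as it has eigenvalues tending to zero, and that the convergence is strong in $H^{-1}$.
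\end{abstract}

\maketitle

By the inequalities of Hersch \cite{Her} and Weinstock \cite{Wei}, the first renormalized Laplace eigenvalue is at most $8\pi$ on the sphere, and the first renormalized Steklov eigenvalue is at most $2\pi$ on the disk. These two surfaces matter for the optimization of eigenvalues in any conformal class $(\Sigma,[g])$. Indeed, an optimizing sequence may concentrate at points, where it looks like a union of spheres or disks, called bubbles.

In \cite{Pvar}, following \cite{P23,P24a}, Petrides studies the infimum $I_F(\Sigma,[g])$ of a non-increasing $\mathcal C^1$ function $F$ of finitely many eigenvalues. His main theorem says that minimizing sequences subconverge weakly to a smooth minimizer, which lives either on $\Sigma$ together with some bubbles, or on bubbles alone. To get a minimizer on $\Sigma$ he needs two assumptions. The first, $a_F=1$, keeps the first eigenvalue away from $0$. The second is the gap
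\begin{equation}\label{gap}
I_F(\Sigma,[g])<I_F(\text{bubble}).
\end{equation}

For the first Laplace eigenvalue, \eqref{gap} was proved in \cite{P14}. For the first Steklov eigenvalue it reads $\sup_{[g]}\bar\sigma_1>2\pi$. This is conjectured, for every surface but the disk, in \cite[Conjecture 1.7]{Med} and in \cite{P25}. It has been proved for all conformal classes on the annulus and the M\"obius band \cite{MP,P25}. The recent existence theorem of Vinokurov \cite{V26} still assumes it.

\medskip

We prove that \eqref{gap} holds on every surface which is not itself a bubble, for Laplace and for Steklov eigenvalues. More precisely, Theorems \ref{main} and \ref{dom} improve \cite[Theorem 1.1]{Pvar} in the following ways.
\begin{itemize}
\item The gap assumption disappears, and a limit made of bubbles alone never occurs.
\item The upper bound on the number of bubbles becomes an equality. This gives a necessary and sufficient condition for the absence of bubbles.
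\item The convergence is strong in $H^{-1}$. For the first Laplace eigenvalue, and under further assumptions for the second, this is due to Karpukhin, Nahon, Polterovich and Stern \cite{KNPS}.
\item $F$ need not be differentiable, and the sequence may consist of arbitrary non-atomic measures.
\end{itemize}

The main new argument is in Section \ref{sec3}. We map $\Sigma$ onto the bubble by a pair of harmonic functions with a simple pole. In the Steklov case, one of them satisfies the Neumann condition and the other the Dirichlet condition. After a dilation by $\eps$, this map pulls eigenfunctions back to approximate eigenfunctions which satisfy the boundary condition exactly. It cannot be a conformal bijection, and this produces a gain of order $\eps^2$. A separation argument then shares the gain among all the eigenvalues. Concentrated test metrics were already used in \cite{P14}, and the conformality of eigenmaps was used to obtain strict inequalities in \cite{P24b,KPS}.

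The other sections build on known ideas. Eigenvalues of measures and their upper semi-continuity come from Kokarev \cite{Kok}. The gluing of Section \ref{sec1} is a version of \cite{CES,FS,P25}. Section \ref{sec2} extends to several eigenvalues the scheme of Vinokurov \cite{V25,V26}, in which regularity is proved directly for an optimal measure, with a trace class multiplier; see also \cite{KS}. Bubble trees and unstable points, used in Section \ref{sec4}, go back to \cite{P18,P19,KNPP}. We give complete proofs because we need these tools for rough measures and non-smooth functionals.

\section{The variational framework}\label{sec1}

\subsection{Setting and main results}
Let $(\Sigma,g)$ be a smooth compact connected surface, orientable or not. The \emph{bubble} $\B$ is the sphere $\mathbb C\cup\{\infty\}$ if $\partial\Sigma=\emptyset$ (closed case), and the disk $\{\operatorname{Im}\zeta\geq0\}\cup\{\infty\}$ otherwise (boundary case). A \emph{configuration} $M$ is a finite disjoint union of bubbles and of at most one copy of $\Sigma$. We write $Y=M$ in the closed case and $Y=\partial M$ in the boundary case. Disks and annuli centered on the boundary are understood to be half-disks and half-annuli.

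Let $\M(M)$ be the set of non-zero, non-atomic, non-negative Radon measures on $Y$, and let $|\mu|$ be the total mass of $\mu$. We set $\D(u,v)=\int\langle\nabla u,\nabla v\rangle dA$ and $\D(u)=\D(u,u)$, and the Laplacian $\Delta$ is non-negative. For $\mu\in\M(M)$ and $k\geq0$, let $\lambda_k(\mu)$ be the infimum of the $t>0$ such that
$$u\mapsto \D(u)-t\int u^2d\mu$$
is negative definite on some $(k+1)$-dimensional subspace of $H^1\cap\mathcal C^0(M)$. It is finite and non-increasing in $\mu$. We set $\bar\lambda_k(\mu)=|\mu|\lambda_k(\mu)$.

We identify a smooth metric with its area measure in the closed case, and with its boundary length measure in the boundary case. Then $\bar\lambda_k$ is the renormalized Laplace eigenvalue in the first case, and the renormalized Steklov eigenvalue $\bar\sigma_k$ in the second. It is bounded on the metrics of a conformal class \cite{Kor,Has}.

Fix $m\geq1$ and write $\bar\lambda=(\bar\lambda_1,\dots,\bar\lambda_m)$. Let $F:[0,\infty)^m\to\R\cup\{+\infty\}$ be continuous, finite on $(0,\infty)^m$, non-increasing in each variable, and such that
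\begin{equation}\label{S}
F(x')<F(x)\quad\text{whenever } 0<x_k<x'_k\text{ for all }k.
\end{equation}
Considering the midpoint, we see that \eqref{S} also holds if some $x_k$ vanish. As in \cite{Pvar}, we set
$$I_F(\Sigma,[g])=\inf_{\tilde g\in[g]}F(\bar\lambda(\tilde g)),\qquad I_{F,a}=\inf_{\tilde g\in[g]}F(0,\dots,0,\bar\lambda_{a+1}(\tilde g),\dots,\bar\lambda_m(\tilde g)),$$
and $a_F$ is the least $a\geq1$ such that $I_F(\Sigma,[g])<I_{F,a}$. By Claim \ref{glue} below, these infima are unchanged if they are taken over all measures on all configurations.

\begin{defi}
Let $\mu\in\M(M)$ have a smooth density on $Y$. An \emph{eigenmap} of $\mu$ is a smooth map $X:M\to\R^N$ whose coordinates are eigenfunctions with positive eigenvalues, and such that $|X|_\Lambda^2:=\langle\Lambda X,X\rangle=1$ on $Y$. Here $\Lambda$ is the diagonal matrix of these eigenvalues. We call $\mu$ \emph{regular} if it has an eigenmap and its density is positive, except at finitely many points in the closed case.
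\end{defi}

An eigenmap is a harmonic map into the ellipsoid $\{|\cdot|_\Lambda=1\}$ in the closed case, and a harmonic map with free boundary on this ellipsoid in the boundary case.

A \emph{scale} is a sequence $(y_n,r_n)$ such that $y_n\in Y(\Sigma)$ converges and $0<r_n\to0$. In a fixed conformal chart at $\lim y_n$, it defines embeddings $\theta_n(\xi)=y_n+r_n\xi$ into $\Sigma$ of compact sets exhausting $\B\setminus\{\infty\}$. Two scales are \emph{separated} if
$$\frac{r_n}{r_n'}+\frac{r'_n}{r_n}+\frac{d_g(y_n,y'_n)}{r_n+r'_n}\to+\infty.$$
We also admit the \emph{base scale} $\theta_n=\mathrm{id}_\Sigma$, which is separated from all the others. The \emph{limit} of a sequence $\mu_n\in\M(\Sigma)$ at a scale is the vague limit of $\tilde\mu_n:=\theta_n^*\mu_n$. The next definition is that of \cite{Pvar}.

\begin{defi}
Probability measures $\mu_n\in\M(\Sigma)$ \emph{bubble tree converge} to a probability measure $\mu\in\M(M)$ if the components of $M$ can be given pairwise separated scales, with the base scale for $\Sigma$, so that on each component the limit of $\mu_n$ is $\mu$ plus finitely many atoms. We also require that $\mu$ charge every component.
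\end{defi}

\begin{theo}\label{main}
Assume that $\Sigma$ is not diffeomorphic to $\B$. Then
$$I_F(\Sigma,[g])<I_F(\B).$$
Let $\mu_n\in\M(\Sigma)$ be probability measures with $F(\bar\lambda(\mu_n))\to I_F(\Sigma,[g])$. Pass to a subsequence along which $\bar\lambda(\mu_n)$ converges, and let $I$ be the number of $k\in\{1,\dots,m\}$ such that $\bar\lambda_k(\mu_n)\to0$. Then $I\leq a_F-1$, and along a further subsequence:
\begin{enumerate}
\item $\mu_n$ bubble tree converges to a regular minimizer $\mu$ on the disjoint union $M$ of $\Sigma$ and of exactly $I$ bubbles;
\item $\tilde\mu_n\to\mu$ strongly in $H^{-1}_{loc}(M\setminus Z)$, for a finite set $Z$;
\item if $I=0$, in particular if $a_F=1$, then $\mu_n\to\mu$ strongly in $H^{-1}(\Sigma)$.
\end{enumerate}
\end{theo}

Here $H^{-1}$ is the dual of $H^1$. The strict inequality comes from a statement in which no functional appears.

\begin{theo}\label{dom}
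Assume that $\Sigma$ is not diffeomorphic to $\B$. There is $\gamma=\gamma(\Sigma,[g],m)>1$ such that, for every metric $h$ on a finite disjoint union of bubbles, some metric $\tilde g\in[g]$ satisfies
$$\bar\lambda_k(\tilde g)\geq\gamma\,\bar\lambda_k(h)\qquad\text{for all }1\leq k\leq m.$$
\end{theo}

Taking $k$ equal disks in Theorem \ref{dom}, and $F(x)=1/x_1$ in Theorem \ref{main}, we obtain the conjecture mentioned above.

\begin{cor}
Let $(\Sigma,g)$ be a compact connected surface with boundary, not diffeomorphic to the disk. Then $\sup_{[g]}\bar\sigma_k>2\pi k$ for all $k\geq1$. The supremum of $\bar\sigma_1$ on $[g]$ is attained by a smooth metric, which admits a free boundary harmonic map into a ball by first eigenfunctions.
\end{cor}

\begin{rem}
Bubbles do occur when $a_F>1$, for instance for $\bar\lambda_2$ on $\mathbb{RP}^2$ \cite{NP}. The constant $\gamma$ cannot be uniform in $[g]$, since $\inf_{[g]}\sup_{\tilde g\in[g]}\bar\sigma_k=2\pi k$ \cite{Med}. Condition \eqref{S} cannot be dropped from Theorem \ref{main}, as constant functions show, but it is not needed for the existence of a minimizer (Remark \ref{noS}). We obtain no rate of convergence, and we do not treat the optimization over all conformal classes.
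\end{rem}

\subsection{Measures with a positive eigenvalue}
We often use logarithmic cut-off functions. They equal $1$ on a disk of radius $\rho^2$, vanish outside the concentric disk of radius $\rho$, and have energy $O(1/|\ln\rho|)$. Since $\mu$ has no atoms, they allow us to take the test functions for $\lambda_k(\mu)$ in $\mathcal C^\infty_c(M\setminus Z)$, for any finite set $Z$.

\begin{cl}\label{basic}
Let $\mu\in\M(M)$ charge each of the $s$ components $M_j$ of $M$, and assume $\lambda_m(\mu)>0$.
\begin{enumerate}
\item Each point has a neighborhood $U$ such that $\lambda_m(\mu)\int u^2d\mu\leq\D(u)$ for all $u$ supported in $U$.
\item Restriction extends to a bounded trace map $H^1(M)\to L^2(\mu)$. On $H=\{u\in H^1:\int_{M_j}u\,d\mu=0\ \forall j\}$, the norm $\D^{1/2}$ is equivalent to the $H^1$ norm. Moreover $\lambda_k(\mu)>0$ if and only if $k\geq s$.
\item Define $T:H\to H$ by $\D(Tu,v)=\int uv\,d\mu$. For $s\leq k\leq m$, the spectral subspace $H_k$ of $T$ for $[0,1/\lambda_k(\mu)]$ has codimension at most $k$ in $H^1$.
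\end{enumerate}
\end{cl}

\begin{proof}
Suppose that (1) fails at $p$. After a logarithmic cut-off, each neighborhood of $p$ supports a function which violates the inequality and vanishes near $p$. We thus find $m+1$ such functions with disjoint supports, against the definition of $\lambda_m(\mu)$.

A partition of unity now gives the boundedness of the trace, and the rest of (2) follows from the Poincar\'e inequality. By density, all $H^1$ functions may then be used as test functions. For (3), the form $\D-\lambda_k(\mu)\int(\cdot)^2d\mu$ is negative definite on the sum of the locally constant functions and of the orthogonal complement of $H_k$ in $H$. So this sum has dimension at most $k$.
\end{proof}

By smooth approximation, the trace commutes with Lipschitz maps, also for $\ell^2$-valued functions. An $H^1$ function which vanishes Lebesgue-a.e.\ on $Y$ vanishes $\mu$-a.e.; in the boundary case this is because it belongs to $H^1_0$.

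\subsection{From measures on configurations to metrics on $\Sigma$}

\begin{cl}\label{glue}
Let $M$ be a configuration, $\nu\in\M(M)$ and $\delta>0$. There is a metric $\tilde g\in[g]$ with $\bar\lambda_k(\tilde g)\geq(1-\delta)\bar\lambda_k(\nu)$ for $1\leq k\leq m$.
\end{cl}

\begin{proof}
\textbf{Step 1: reduction to $M=\Sigma$.} If $\Sigma$ is absent from $M$, we add it with zero mass, which does not change the eigenvalues. Let $l$ be the number of bubbles. Remove one coordinate disk of radius $r$ from each bubble and $l$ disjoint ones from $\Sigma$, all centered on $Y$, and call the rest $U_r$. Then $U_{r^2}$ embeds conformally in $\Sigma$, preserving $Y$: we put each truncated bubble inside one of the holes. Let $\nu'$ be the image of $\nu|_{U_r}$.

Given $u$ on $\Sigma$, let $\hat u$ on $M$ equal $u$ on $U_r$ and be harmonic in the removed disks. For half-disks we first take the even reflection. Let $L=\ln(1/r)$. For the Fourier mode $j$ on the circle of radius $r$, the least energy on the annulus $r^2<|z|<r$ is $\tanh(|j|L)$ times the least energy on the disk. Hence $\D(\hat u)\leq\coth(L)\D(u)$, while $\int\hat u^2d\nu\geq\int u^2d\nu'$. Therefore $\lambda_k(\nu')\geq\tanh(L)\lambda_k(\nu)$, and $|\nu'|\to|\nu|$ as $r\to0$.

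\step{Step 2: smoothing.} Let $\nu\in\M(\Sigma)$. We may assume $\lambda_m(\nu)>0$. The space $H_k$ of Claim \ref{basic} is the common kernel of finitely many $\ell_i\in H^{-1}$. If a diffeomorphism $\tau$ tends to the identity in $\mathcal C^\infty$, then $\ell_i(\cdot\circ\tau)\to\ell_i$ in $H^{-1}$, by density of smooth functions. So for $u\in H_k$, the function $u\circ\tau$ is at distance $o(1)\D(u)^{1/2}$ from $H_k$. Uniformly on $H_k$ we get
\begin{equation}\label{smoothing}
\lambda_k(\nu)\int u^2\,d(\tau_*\nu)\leq(1+o(1))\D(u).
\end{equation}
Choose vector fields on $\Sigma$ which are tangent to $Y$ and span $TY$. Let $\tau_t$ be the composition of their flows at times $t=(t_1,\dots,t_N)$. For $p\in Y$, the map $t\mapsto\tau_t(p)$ is a submersion into $Y$ near $t=0$. So the average of $(\tau_t)_*\nu$ against a smooth probability density supported near $0$ has a smooth density on $Y$. Adding a small constant to this density gives a metric in $[g]$. It still satisfies \eqref{smoothing}, and $H_k$ has codimension at most $k$, so the claim follows.
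\end{proof}

\begin{defi}
A point $x\in[0,\infty)^m$ is \emph{undominated} if no metric $\tilde g\in[g]$ satisfies $\bar\lambda_k(\tilde g)>x_k$ for all $k$. For such an $x$, a probability measure $\mu\in\M(M)$ is \emph{$x$-optimal} if it charges every component of $M$ and $\lambda_k(\mu)\geq x_k$ for $1\leq k\leq m$.
\end{defi}

Metrics on $\Sigma$ have $\bar\lambda_1>0$. Hence an undominated $x$ is non-zero, and Claim \ref{glue} gives the following comparison principle, valid on every configuration:
\begin{equation}\label{comp}
x\text{ undominated},\quad \lambda_k(\nu)\geq x_k\ \text{ for }1\leq k\leq m\quad\Longrightarrow\quad|\nu|\leq1.
\end{equation}

\section{Regularity of optimal measures}\label{sec2}

This section is devoted to the following result.

\begin{prop}\label{reg}
If $x$ is undominated, every $x$-optimal measure is regular.
\end{prop}

Let $\mu$ be $x$-optimal on a configuration $M$ with $s$ components, and let $\lambda_k=\lambda_k(\mu)$. Then $\lambda_m>0$ and Claim \ref{basic} applies. An eigenfunction for $\lambda$ is a $\phi\in H^1$ such that $\D(\phi,v)=\lambda\int\phi v\,d\mu$ for all $v\in H^1$. We do not know yet that the trace is compact, so an eigenspace could be trivial or infinite-dimensional.

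\subsection{An eigenmap with values in $\ell^2$}

\begin{cl}\label{first}
Let $\nu$ be a probability measure with smooth density on $Y$. There is an eigenfunction $\phi$, for one of $\lambda_s,\dots,\lambda_m$, such that $\int\phi^2d\nu\geq\int\phi^2d\mu=1$.
\end{cl}

\begin{proof}
Assume the contrary, and set $\mu_t=(1-t)\mu+t\nu$. We show that, for $s\leq k\leq m$ and small $t>0$,
\begin{equation}\label{sup}
\sup\Big\{\int u^2d\mu_t:\ u\in H_k,\ \D(u)=1\Big\}<\lambda_k^{-1}.
\end{equation}
If not, there are $t_n\to0$ and $u_n\in H_k$ with $\D(u_n)=1$ and $\int u_n^2d\mu_{t_n}\geq\lambda_k^{-1}-t_n^2$. Since $\int u_n^2d\mu\leq\lambda_k^{-1}$, we obtain
$$\int u_n^2d\nu\geq\lambda_k^{-1}-t_n\qquad\text{and}\qquad\int u_n^2d\mu\to\lambda_k^{-1}.$$
The operator $\lambda_k^{-1}-T$ is non-negative on $H_k$, so $(\lambda_k^{-1}-T)u_n\to0$. A weak limit $\phi$ of $u_n$ is therefore an eigenfunction for $\lambda_k$. Since $H^1\to L^2(\nu)$ is compact,
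$$\int\phi^2d\nu\geq\lambda_k^{-1}\geq\lambda_k^{-1}\D(\phi)=\int\phi^2d\mu.$$
In particular $\phi\neq0$, against our assumption. This proves \eqref{sup}.

Thus $\lambda_k(\mu_t)>x_k$ for $s\leq k\leq m$, while $x_k=0$ for $k<s$. For small $\delta>0$, the measure $(1+\delta)\mu_t$ contradicts \eqref{comp}.
\end{proof}

\begin{cl}
There is $X=(X_i)\in H^1(M,\ell^2)$, whose coordinates are eigenfunctions with eigenvalues $\Lambda_i\in\{\lambda_s,\dots,\lambda_m\}$, such that $|X|_\Lambda\leq1$ on $M$ and $|X|_\Lambda=1$ on $Y$, Lebesgue-a.e.\ and $\mu$-a.e.
\end{cl}

\begin{proof}
Give the eigenspaces $\mathcal E_\lambda$, for $\lambda\in\{\lambda_s,\dots,\lambda_m\}$, the scalar product of $L^2(\mu)$. Let $\mathcal A$ be the set of families $A=(A_\lambda)$ of non-negative trace class operators on these spaces, with total trace at most $1$. It is convex and weak$\star$ compact.

For $\nu$ as in Claim \ref{first}, the form $\int\phi^2d\nu$ defines a compact operator $K_\nu$ on each $\mathcal E_\lambda$. So $\operatorname{tr}(AK_\nu)$ is weak$\star$ continuous in $A$, and it is affine in $A$ and in $\nu$. Claim \ref{first} says that $\max_A\operatorname{tr}(AK_\nu)\geq1$ for every $\nu$. By the minimax theorem \cite{Fan}, one $A$ satisfies $\operatorname{tr}(AK_\nu)\geq1$ for all $\nu$. Diagonalizing it, we obtain $X\in H^1(M,\ell^2)$ such that $\varrho=|X|_\Lambda$ satisfies
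$$\int\varrho^2d\mu\leq1\qquad\text{and}\qquad\varrho\geq1\ \text{ a.e.\ on }Y.$$

Then $(1-\varrho)_+$ vanishes $\mu$-a.e., and so $\varrho=1$ $\mu$-a.e. We test the equations against $(1-1/\max(1,\varrho))\Lambda X$, which vanishes $\mu$-a.e. This gives
$$\int_{\{\varrho>1\}}\Big(\big(1-\varrho^{-1}\big)|\nabla X|_\Lambda^2+\varrho^{-1}|\nabla\varrho|^2\Big)dA=0.$$
Hence $(\varrho-1)_+$ is locally constant. It is zero because $\mu$ charges every component.
\end{proof}

\subsection{Decay of the mass and compactness of the trace}

\begin{cl}
There are $C,\alpha>0$ such that $\mu(B_r(y))\leq Cr^\alpha$ for all $y$ and $r$. The trace $H^1\to L^2(\mu)$ is compact.
\end{cl}

\begin{proof}
It suffices to consider $y\in Y$ and $r$ so small that Claim \ref{basic}(1) holds on $B_{2r}=B_{2r}(y)$. Let $\eta\in\mathcal C_c^\infty(B_{2r})$ equal $1$ on $B_r$, with $0\leq\eta\leq1$ and $|\nabla\eta|\leq C/r$.

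If $|c|_\Lambda=1$, then $\langle\Lambda X,X-c\rangle=\frac12|X-c|_\Lambda^2$ $\mu$-a.e. Testing the equations against $\eta^2(X-c)$ and using $\Lambda_i\leq\lambda_m$, we get
$$\D(\eta(X-c))-\int|\nabla\eta|^2|X-c|^2dA=\frac12\int\eta^2|X-c|_\Lambda^2d\mu\leq\frac12\D(\eta(X-c)).$$
With $e(r)=\int_{B_r}|\nabla X|^2dA$ and $P=B_{2r}\setminus B_r$, it follows that $e(r)\leq Cr^{-2}\int_P|X-c|^2dA$. We take $c=X(y')$ and average over $y'\in P\cap Y$. The Poincar\'e and trace inequalities on $P$ give $e(r)\leq C(e(2r)-e(r))$. By the usual hole-filling iteration, $e(r)\leq Cr^{2\alpha}$ for some $\alpha>0$. Testing against $\eta X$ now yields
$$\mu(B_r)\leq e(2r)+Ce(2r)^{1/2}\leq Cr^\alpha.$$

Let $u_r(y)$ be the mean of $u$ on $B_r(y)$. We have $|u_r(y)-u_{2r}(y)|^2\leq C\int_{B_{2r}(y)}|\nabla u|^2$, so Fubini's theorem gives $\|u_r-u_{2r}\|^2_{L^2(\mu)}\leq Cr^\alpha\D(u)$. Summing over dyadic radii, we see that the trace is a norm limit of the compact operators $u\mapsto u_r$.
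\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
The eigenspaces are now finite-dimensional, so $X$ has finitely many coordinates. If $v\in H^1\cap L^\infty$ satisfies $\langle\Lambda X,v\rangle=0$ a.e.\ on $Y$, the same holds $\mu$-a.e., and so $\D(X,v)=0$. Thus $X$ is weakly harmonic into the ellipsoid, or weakly harmonic with free boundary on it. In dimension two such maps are smooth \cite{Hel}, up to the boundary in the second case \cite{Sch,DLP}.

Taking the scalar product of the equation with $X$, we see that $\mu$ has a smooth density $V$. Since $\mu$ charges every component, $X$ is non-constant on each of them. In the closed case, $\Delta|X|^2_\Lambda=0$ gives
\begin{equation}\label{dens}
V=\frac{|\nabla X|_\Lambda^2}{|\Lambda X|^2},
\end{equation}
and the zeros of the differential of a non-constant harmonic map are isolated. In the boundary case, $|X|_\Lambda^2$ is subharmonic, non-constant and equal to $1$ on the boundary. With $\mathbf n$ the outer normal, the Hopf lemma gives $2V|\Lambda X|^2=\partial_{\mathbf n}|X|_\Lambda^2>0$.
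\end{proof}

\section{Replacement of a bubble by the surface}\label{sec3}

In this section $\Sigma$ is not diffeomorphic to $\B$. Our goal is the following.

\begin{prop}\label{repl}
Let $\mu$ be a regular probability measure on $\B$. There is $\nu\in\M(\Sigma)$ such that $\bar\lambda_k(\nu)>\lambda_k(\mu)$ for $1\leq k\leq m$.
\end{prop}

\begin{cor}\label{nobub}
If $x$ is undominated, no union of bubbles carries an $x$-optimal measure.
\end{cor}

\begin{proof}
Such a measure is regular by Proposition \ref{reg}, and so is its restriction $\mu^1$ to one bubble. By Proposition \ref{repl} and scaling, there is $\nu\in\M(\Sigma)$ with $|\nu|>|\mu^1|$ and $\lambda_k(\nu)\geq\lambda_k(\mu^1)$ for $k\leq m$. Replacing this bubble by $(\Sigma,\nu)$ contradicts \eqref{comp}.
\end{proof}

Let $d=\dim Y$, and let $V(\zeta)$ be the density of $\mu$ with respect to the Lebesgue measure of $\mathbb C$ (if $d=2$) or of $\R$ (if $d=1$). After a translation, $V(0)>0$. With $\zeta=\zeta_1+i\zeta_2$, an eigenfunction $\phi$ with eigenvalue $\lambda$ is smooth on $\B$ and solves
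$$\Delta\phi=\lambda V\phi\quad(d=2),\qquad\text{or}\qquad\Delta\phi=0,\ \ -\partial_{\zeta_2}\phi=\lambda V\phi\ \text{ on }\R\quad(d=1).$$
Smoothness at $\infty$ gives
\begin{equation}\label{decay}
V\leq C(1+|\zeta|)^{-2d},\qquad|\phi_{\zeta\zeta}|\leq C(1+|\zeta|)^{-3},\qquad|\nabla(\phi\,\phi_{\zeta\zeta})|\leq C.
\end{equation}

\subsection{A harmonic map with one pole}
Fix $p\in Y(\Sigma)$ and a conformal coordinate $z$ centered at $p$, defined on a neighborhood of $\{|z|\leq1\}$. In the boundary case it takes values in $\{\operatorname{Im}z\geq0\}$. There is a harmonic function $W=a+ib$ on $\Sigma\setminus\{p\}$ such that
$$W+\frac1z\ \text{ is smooth near }p,\qquad\partial_{\mathbf n}a=0\ \text{ and }\ b=0\ \text{ on }\partial\Sigma\setminus\{p\}.$$
Indeed, if $\chi$ is a radial cut-off, $-\chi/z$ satisfies these boundary conditions and its Laplacian away from $p$ is smooth. It remains to solve a Poisson equation for each of the real and imaginary parts. When there is no Dirichlet condition, the right-hand side has zero integral because it is odd in $\operatorname{Re}z$ or in $\operatorname{Im}z$.

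In the boundary case, the maximum principle gives $b>0$ in the interior and $\partial_{\mathbf n}b<0$ on $\partial\Sigma\setminus\{p\}$. In both cases, $W$ extends to a smooth map $\Sigma\to\B$ with $W^{-1}(\partial\B)=\partial\Sigma$ and $W^{-1}(\infty)=\{p\}$, and it is a local diffeomorphism at $p$. Let $N_W(\xi)$ be the number of preimages of $\xi$, and set
$$S=|\nabla a|^2-|\nabla b|^2+2i\langle\nabla a,\nabla b\rangle,\qquad\Theta=|\nabla W|^2-2|\operatorname{Jac}W|\geq0.$$
In the chart, $S\,dA=4W_zW_{\bar z}\,d^2z$ and $\Theta\,dA=4\min(|W_z|^2,|W_{\bar z}|^2)\,d^2z$. Hence $\Theta$ is bounded, and for some $\beta\in\mathbb C$,
\begin{equation}\label{Sexp}
S\,dA=\big(\beta z^{-2}+O(|z|^{-1})\big)d^2z .
\end{equation}

\begin{cl}\label{kappa}
The function $N_W-1$ is a.e.\ non-negative, integrable and compactly supported, and
$$\kappa:=\int_\Sigma\Theta\,dA+2\int_{\B}(N_W(\xi)-1)\,d^2\xi>0.$$
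\end{cl}

\begin{proof}
We have $N_W=1$ near $\infty$. So $W$ has degree $1$ modulo $2$, and $N_W\geq1$ a.e. Integrability follows from the area formula.

If $\kappa=0$, then $W$ is weakly conformal and $N_W=1$ a.e. Being harmonic and non-constant, $W$ is then locally holomorphic or anti-holomorphic, so it is open on the interior of $\Sigma$. An open map with $N_W=1$ a.e.\ is injective. Thus $W$ is a homeomorphism between the interiors of $\Sigma$ and $\B$, which is excluded.
\end{proof}

\subsection{Test measures and approximate eigenfunctions}
Let $\eps=2^{-J}$ with $J\to\infty$. For a function $\phi$ on $\B$, write $\phi^\eps=\phi(\eps W)$. We define
$$\mu_\eps=\tfrac12\eps^2|\nabla W|^2\,V(\eps W)\,dA\quad(d=2),\qquad\mu_\eps=\eps\,|\partial_{\mathbf n}b|\,V(\eps a)\,dL\quad(d=1).$$
With $r=d_g(p,\cdot)$, \eqref{decay} bounds the density of $\mu_\eps$ by $C\eps^d(\eps+r)^{-2d}$. In the variable $\zeta=-\eps/z$, the map $\eps W$ converges smoothly to the identity on compact subsets of $\B\setminus\{0\}$, and the density of $\mu_\eps$ converges uniformly there to that of $\mu$. In particular, for continuous $\phi$ on $\B$,
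\begin{equation}\label{weak}
\int\phi^\eps d\mu_\eps\to\int\phi\,d\mu.
\end{equation}

Let $\phi$ be an eigenfunction of $\mu$ with eigenvalue $\lambda$. Since $W$ is harmonic,
$$\Delta\phi^\eps=\tfrac12\eps^2|\nabla W|^2(\Delta\phi)(\eps W)+R_\eps,\qquad R_\eps=-2\eps^2\operatorname{Re}\big(\phi_{\zeta\zeta}(\eps W)\,S\big).$$
In the boundary case, the conditions on $a$ and $b$ give
$$\partial_{\mathbf n}\phi^\eps=\eps\,(\partial_{\zeta_2}\phi)(\eps a)\,\partial_{\mathbf n}b=\lambda\,\phi^\eps\,\eps|\partial_{\mathbf n}b|V(\eps a).$$
So in both cases, for all $u\in H^1(\Sigma)$,
\begin{equation}\label{quasi}
q_\eps(\phi^\eps,u):=\D(\phi^\eps,u)-\lambda\int\phi^\eps u\,d\mu_\eps=\int_\Sigma R_\eps u\,dA,\qquad|R_\eps|\leq\frac{C\eps^2}{(\eps+r)^2}.
\end{equation}
The bound on $R_\eps$ comes from \eqref{decay} and \eqref{Sexp}.

For a fixed $f\in\mathcal C^\infty(\B)$ with $\int f\,d\mu=0$, to be chosen later, we set
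$$\nu_\eps=(1+\eps^2f^\eps)\mu_\eps,\qquad\|u\|_\eps^2=\D(u)+\int u^2d\nu_\eps.$$

\begin{cl}\label{conv}
We have $\lambda_k(\nu_\eps)\to\lambda_k(\mu)$ for every $k$, and for all $u\in H^1(\Sigma)$,
\begin{equation}\label{res}
\Big|\D(\phi^\eps,u)-\lambda\int\phi^\eps u\,d\nu_\eps\Big|\leq C\eps^2J^2\|u\|_\eps .
\end{equation}
\end{cl}

\begin{proof}
Let $A_0=\{|z|\leq\eps\}$, $A_j=\{2^{j-1}\eps\leq|z|\leq2^j\eps\}$ for $0<j<J$, and $A_J=\Sigma\setminus\{|z|<1/2\}$. After rescaling, these sets satisfy uniform Poincar\'e and trace inequalities. The mean of $u$ on $A_0$ is $O(\|u\|_\eps)$, because the rescaled measure $\nu_\eps$ has bounded density and mass bounded below there. The means on consecutive sets differ by $O(\D(u)^{1/2})$. Therefore
\begin{equation}\label{dyadic}
\fint_{A_j}u^2\leq C(1+j)^2\|u\|_\eps^2,\qquad\int_{A_j}u^2d\nu_\eps\leq C2^{-jd}(1+j)^2\|u\|^2_\eps .
\end{equation}
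By the first bound, $\int_{A_j}|R_\eps u|\,dA\leq C\eps^2(1+j)\|u\|_\eps$. Summing over $j$ in \eqref{quasi} gives \eqref{res}.

Using the $\phi^\eps$ as test functions, \eqref{weak} and \eqref{res} give $\limsup\lambda_k(\nu_\eps)\leq\lambda_k(\mu)$. Conversely, take $L^2(\nu_\eps)$-orthonormal eigenfunctions for $\lambda_0(\nu_\eps),\dots,\lambda_k(\nu_\eps)$. In the variable $\zeta=-\eps/z$, they subconverge weakly in $H^1_{loc}(\B\setminus\{0\})$. The limits have finite energy, so they belong to $H^1(\B)$. By the second bound in \eqref{dyadic}, no $L^2$ mass is lost at $0$, so the limits are orthonormal in $L^2(\mu)$. Lower semi-continuity of $\D$ gives $\lambda_k(\mu)\leq\liminf\lambda_k(\nu_\eps)$.
\end{proof}

\subsection{The term of order $\eps^2$}

\begin{cl}\label{order}
For every eigenfunction $\phi$ of $\mu$, we have $q_\eps(\phi^\eps,\phi^\eps)=O(\eps^2)$.
\end{cl}

\begin{proof}
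By \eqref{quasi}, we must bound $\int G(\eps W)S\,dA$, where $G=\phi\,\phi_{\zeta\zeta}$. The regions $\{|z|\leq\eps\}$ and $\Sigma\setminus\{|z|\leq1\}$ contribute $O(1)$, by the pointwise bound in \eqref{quasi}. In between, $G(\eps W)=G(0)+O(\eps/|z|)$. By \eqref{Sexp}, the integrand is then
$$G(0)\beta z^{-2}+O(|z|^{-1})+O(\eps|z|^{-3}).$$
The first term has zero integral on annuli and on half-annuli. The other two contribute $O(1)$.
\end{proof}

\begin{cl}\label{gain}
For every eigenmap $X$ of $\mu$, there is $c_X>0$ such that
$$\D(X^\eps)=1+c_X\eps^2+o(\eps^2).$$
\end{cl}

\begin{proof}
We first recall why $X$ is weakly conformal. Since $|X|_\Lambda=1$ on $Y$, the equation shows that $\sum_i(\partial_\zeta X_i)^2$ is holomorphic, and real on $\R$ in the boundary case. It is $O(|\zeta|^{-4})$ at infinity. So it vanishes, by reflection and Liouville's theorem.

Set $\rho=\frac12|\nabla X|^2$. Since $V(0)>0$, we have $\rho(0)>0$. This follows from \eqref{dens} in the closed case, and from $-\partial_{\zeta_2}X=V\Lambda X$ in the boundary case. Moreover
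$$1=\int|X|_\Lambda^2d\mu=\D(X)=2\eps^2\int_\B\rho(\eps\xi)\,d^2\xi.$$
By conformality, $|\nabla X^\eps|^2=\eps^2\rho(\eps W)\big(\Theta+2|\operatorname{Jac}W|\big)$. The area formula gives
$$\frac{\D(X^\eps)-1}{\eps^2}=\int_\Sigma\rho(\eps W)\,\Theta\,dA+2\int_\B\rho(\eps\xi)(N_W(\xi)-1)\,d^2\xi .$$
By dominated convergence and Claim \ref{kappa}, this tends to $c_X=\kappa\rho(0)>0$.
\end{proof}

The map $\eps W$ sends $Y(\Sigma)$ into $Y(\B)$, so $|X^\eps|_\Lambda=1$ on $Y(\Sigma)$. Hence every eigenmap satisfies
\begin{equation}\label{trace}
\sum_iq_\eps(X_i^\eps,X_i^\eps)=\D(X^\eps)-|\mu_\eps|,
\end{equation}
where each $q_\eps$ is taken with the eigenvalue of $X_i$. Since $\mu$ has an eigenmap, Claims \ref{order} and \ref{gain} imply $|\mu_\eps|=1+O(\eps^2)$.

Let $\mathcal E_\lambda$ be the eigenspace of $\mu$ for $\lambda\in\mathcal L:=\{\lambda_1(\mu),\dots,\lambda_m(\mu)\}$. Along a subsequence, the bounded quadratic forms
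$$\phi\in\mathcal E_\lambda\ \mapsto\ \eps^{-2}\Big(q_\eps(\phi^\eps,\phi^\eps)+\lambda(|\mu_\eps|-1)\int\phi^2d\mu\Big)$$
converge to forms $Q_\lambda$, which do not depend on $f$. By \eqref{trace} and Claim \ref{gain}, every eigenmap with eigenvalues $\Lambda_i\in\mathcal L$ satisfies
\begin{equation}\label{pos}
\sum_iQ_{\Lambda_i}(X_i)=c_X>0.
\end{equation}

\subsection{Choice of the perturbation and conclusion}

\begin{cl}\label{HB}
There is $f\in\mathcal C^\infty(\B)$ with $\int f\,d\mu=0$ such that, for each $\lambda\in\mathcal L$, the form $Q_\lambda(\phi)-\lambda\int f\phi^2d\mu$ is positive definite on $\mathcal E_\lambda$.
\end{cl}

\begin{proof}
As $f$ varies, these families of forms describe an affine subspace of a finite-dimensional space. Suppose that it misses the open convex cone of positive definite families. Then some non-zero linear functional is non-negative on the cone and non-positive on the subspace.

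Being non-negative on the cone, this functional has the form $(P_\lambda)\mapsto\sum_iP_{\Lambda_i}(X_i)$, for finitely many non-zero $X_i\in\mathcal E_{\Lambda_i}$. Being non-positive on the subspace, it satisfies
$$\sum_iQ_{\Lambda_i}(X_i)\leq0\qquad\text{and}\qquad\int f|X|_\Lambda^2d\mu=0\ \text{ whenever }\int f\,d\mu=0.$$
Since $\mu$ has full support in $Y$, the function $|X|_\Lambda$ is a positive constant on $Y$. A multiple of $X$ is then an eigenmap, which contradicts \eqref{pos}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{repl}]
Take $f$ from Claim \ref{HB}. Fix $1\leq k\leq m$, and set $\lambda=\lambda_k(\mu)$ and $q(u)=\D(u)-\lambda\int u^2d\nu_\eps$. Let $\Pi$ be the spectral projection of $\nu_\eps$ for the eigenvalues which tend to $\lambda$. By Claim \ref{conv}, it has rank $\dim\mathcal E_\lambda$, and the other eigenvalues stay away from $\lambda$. So the operator representing $q$ for the norm $\|\cdot\|_\eps$ has a uniformly bounded inverse on $\ker\Pi$.

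By \eqref{res}, uniformly for $\phi\in\mathcal E_\lambda$ with $\int\phi^2d\mu=1$,
$$\|\phi^\eps-\Pi\phi^\eps\|_\eps=O(\eps^2J^2),\qquad q(\Pi\phi^\eps)=q(\phi^\eps)+O(\eps^4J^4),\qquad\int(\Pi\phi^\eps)^2d\nu_\eps\to1.$$
In particular $\phi\mapsto\Pi\phi^\eps$ maps $\mathcal E_\lambda$ onto the range of $\Pi$. We choose a normalized $\phi$, depending on $\eps$, such that $\Pi\phi^\eps$ is an eigenfunction for $\lambda_k(\nu_\eps)$. By Claim \ref{order} and \eqref{weak},
$$\lambda_k(\nu_\eps)-\lambda=q_\eps(\phi^\eps,\phi^\eps)-\eps^2\lambda\int f\phi^2d\mu+o(\eps^2).$$
Since $\int f\,d\mu=0$, we also have $|\nu_\eps|=|\mu_\eps|+o(\eps^2)=1+O(\eps^2)$. Multiplying the two expansions,
$$\bar\lambda_k(\nu_\eps)-\lambda=\eps^2\Big(Q_\lambda(\phi)-\lambda\int f\phi^2d\mu\Big)+o(\eps^2).$$
By Claim \ref{HB}, this is positive for small $\eps$ in our subsequence.
\end{proof}

\section{Convergence of minimizing sequences}\label{sec4}

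Theorem \ref{main} will follow from a statement in which $F$ plays no role.

\begin{prop}\label{seq}
Assume that $\Sigma$ is not diffeomorphic to $\B$. Let $\mu_n\in\M(\Sigma)$ be probability measures such that $\bar\lambda(\mu_n)$ tends to an undominated point $x$ with exactly $I$ zero coordinates. Then a subsequence bubble tree converges to a regular $x$-optimal measure on the union of $\Sigma$ and $I$ bubbles, and items (2) and (3) of Theorem \ref{main} hold.
\end{prop}

\subsection{Construction of the bubble tree}
In the next claim, $\Sigma$ may be a bubble and $x$ need not be undominated.

\begin{cl}\label{tree}
Let $\mu_n\in\M(\Sigma)$ be probability measures with $\bar\lambda(\mu_n)\to x$ and $x_m>0$. A subsequence bubble tree converges to some $\mu\in\M(M)$ with $\lambda_k(\mu)\geq x_k$ for $k\leq m$. Moreover, there is a finite set $Z\subset M$ with the following properties. The maps $\theta_n$ embed each compact subset of $M\setminus Z$ in $\Sigma$ for large $n$. We have $\tilde\mu_n\to\mu$ vaguely on $M\setminus Z$. For $0\leq\eta\in\mathcal C_c^\infty(M\setminus Z)$, any neighborhood $\Omega$ of its support and large $n$,
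\begin{equation}\label{bound}
\int\eta u^2d\tilde\mu_n\leq C_{\eta,\Omega}\|u\|_{H^1(\Omega)}^2.
\end{equation}
\end{cl}

\begin{proof}
\textbf{Step 1: unstable points.} Fix a scale and a countable basis of disks. Call a disk stable for $n$ if $\frac{x_m}2\int u^2d\tilde\mu_n\leq\D(u)$ for all $u$ supported in it. Along a diagonal subsequence, each disk is either stable for all large $n$ or unstable for all large $n$. There cannot be $m+1$ disjoint unstable disks, so at most $m$ points lie in no stable disk. Away from these points, \eqref{bound} holds by a partition of unity, and logarithmic cut-offs show that the limit has no atoms.

\step{Step 2: upper semi-continuity.} Consider $s$ pairwise separated scales at which the limit has a non-zero non-atomic part. These parts define a measure $\mu$ on a configuration $M$. Let $Z$ consist of the points of Step 1 and of the points $\infty$ of the bubbles.

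Of two separated scales, one, seen from the other, either escapes to infinity or shrinks to a point. Since it carries positive mass, such a point is an atom, so it lies in $Z$. This gives the embedding property.

We can therefore transplant to $\Sigma$ any finite-dimensional subspace of $\mathcal C_c^\infty(M\setminus Z)$. This preserves $\D$, and $\int\phi^2d\tilde\mu_n\to\int\phi^2d\mu$. Hence $x_k\leq\lambda_k(\mu)$. Since $\lambda_{s-1}(\mu)=0$, we also get $s\leq m$.

\step{Step 3: no mass is lost.} Choose a subsequence and a family of scales as in Step 2 with $s\geq0$ maximal. Suppose that $\delta=1-|\mu|>0$. Let compact sets $K_n$ exhaust $M\setminus Z$ so slowly that $\mu_n(\theta_n(K_n))\to|\mu|$. Let $\nu_n$ be the restriction of $\mu_n$ to the complement of $\theta_n(K_n)$, so that $|\nu_n|\to\delta$.

Every limit of $\nu_n$, at any scale and along any subsequence, is purely atomic. If the scale is separated from the chosen ones, this follows from maximality. Otherwise, along a subsequence, it agrees with one of them up to convergent affine maps, and the limit is carried by a finite set.

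Let $r_n$ be the least radius of a closed ball $\bar B_{r_n}(y_n)$, with $y_n\in Y$, whose $\nu_n$-mass is at least $\delta/2$. Consider a limit of $\nu_n$ at the scale $(y_n,r_n)$, or at the base scale if $r_n\not\to0$. It is non-zero and purely atomic. By minimality of $r_n$, its atoms have mass at most $\delta/2$. Pick one, of mass $a_0>0$. Slowly shrinking logarithmic cut-offs around it give functions $0\leq\chi_n^0\leq1$ on $\Sigma$ with
$$\D(\chi^0_n)\to0,\qquad\nu_n(\{\chi_n^0=1\})\to a_0,\qquad\nu_n(\{\chi^0_n>0\})\to a_0.$$

The restriction of $\nu_n$ to $\{\chi_n^0=0\}$ has mass tending to $\delta-a_0>0$, and its limits are again purely atomic. So we can iterate. We obtain $\chi_n^0,\dots,\chi_n^m$, with energies tending to $0$, such that the sets
$$P_n^i=\{\chi_n^i=1\}\cap\bigcap_{j<i}\{\chi_n^j=0\}$$
have $\mu_n$-mass bounded below. On $P_n^i$ we have $|\sum_jc_j\chi_n^j|\geq|c_i|-\sum_{j>i}|c_j|$. For a suitable $i$, the right-hand side is at least $C_m^{-1}\max_j|c_j|$. Hence $\lambda_m(\mu_n)\to0$, a contradiction.
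\end{proof}

From now on we are in the setting of Proposition \ref{seq}. Since $x\neq0$ and its coordinates are non-decreasing, $x_m>0$. The limit $\mu$ given by Claim \ref{tree} is $x$-optimal. It is regular by Proposition \ref{reg}, and $\Sigma$ is a component of $M$ by Corollary \ref{nobub}.

\subsection{The number of bubbles}

\begin{cl}
The configuration $M$ has $s=I+1$ components.
\end{cl}

\begin{proof}
We have $x_k\leq\lambda_k(\mu)=0$ for $k<s$, so we must show that $x_s>0$. Suppose that $x_s=0$. On each component $M_j$, fix $0\leq\eta_j\in\mathcal C_c^\infty(M_j\setminus Z)$ with $\int\eta_jd\mu>0$. Since $\lambda_s(\mu_n)\to0$, there are functions $v_n$ on $\Sigma$ such that, with $\tilde v_n=v_n\circ\theta_n$,
$$\int v_n^2d\mu_n=1,\qquad\D(v_n)\to0,\qquad\int\eta_j\tilde v_n\,d\tilde\mu_n=0\quad\text{for the $s$ indices }j.$$
By the Poincar\'e inequality, on each component $\tilde v_n$ is close in $H^1_{loc}(M\setminus Z)$ to a constant. By \eqref{bound} and the last condition, these constants tend to $0$. By \eqref{bound} again, $v_n$ is asymptotically orthogonal, for $\D$ and in $L^2(\mu_n)$, to every transplanted test function. Adding $v_n$ to the test spaces of Step 2 above, we get
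$$x_{k+1}\leq\lambda_k(\mu)\qquad\text{for }s\leq k<m.$$

Now add to $(M,\mu)$ a round bubble of mass $t>0$, so small that its first positive eigenvalue exceeds $\lambda_m(\mu)$. The resulting measure $\mu'$ satisfies $\lambda_{k+1}(\mu')=\lambda_k(\mu)$ for $k<m$. Hence $\lambda_k(\mu')\geq x_k$ for all $k\leq m$, while $|\mu'|=1+t$. This contradicts \eqref{comp}.
\end{proof}

\subsection{Strong convergence}
The idea is that a defect of compactness acts on the eigenvalues like additional mass, which \eqref{comp} forbids.

\begin{cl}\label{strong}
If $\eta\in\mathcal C_c^\infty(M\setminus Z)$ and $0\leq\eta\leq1$, then $\eta(\tilde\mu_n-\mu)\to0$ in $H^{-1}(M)$.
\end{cl}

\begin{proof}
Define $w_n\in H^1(M)$ by
$$\D(w_n,v)+\int w_nv\,dA=\int\eta v\,d(\tilde\mu_n-\mu)\qquad\text{for all }v\in H^1(M).$$
By \eqref{bound} and vague convergence, $w_n\rightharpoonup0$ in $H^1$. Along a subsequence, $|\nabla w_n|^2dA$ converges weakly to a measure $\omega$. We must show that $\omega=0$.

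For smooth $\phi$, the choice $v=\phi^2w_n$ gives
\begin{equation}\label{defect}
\int\eta\phi^2w_n\,d\tilde\mu_n\to\int\phi^2d\omega.
\end{equation}
We also have $\|\phi w_n\|_{H^1}^2\to\int\phi^2d\omega$. So the Cauchy--Schwarz inequality and \eqref{bound} yield
$$\int\phi^2d\omega\leq C\Big(\int\phi^2d\omega\Big)^{1/2}\Big(\int\phi^2d\mu\Big)^{1/2}.$$
Thus $\omega\leq C\mu$. In particular $\omega$ is non-atomic and carried by $Y$.

For $t>0$ and $\phi\in\mathcal C_c^\infty(M\setminus Z)$, set $\phi_n=\phi(1+t\eta w_n)$. Then $\phi_n^2\geq\phi^2+2t\eta\phi^2w_n$ and $\D(\phi_n)\to\D(\phi)+t^2\int\eta^2\phi^2d\omega$. By \eqref{defect},
$$\limsup_{n\to\infty}\Big(\D(\phi_n)-t\int\phi_n^2d\tilde\mu_n\Big)\leq\D(\phi)-t\int\phi^2d(\mu+t\omega),$$
uniformly on bounded subsets of finite-dimensional spaces. Transplanting the $\phi_n$, we see that $t>\lambda_k(\mu+t\omega)$ implies $x_k\leq t$.

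Let $c>0$ be smaller than all the positive $x_k$. If $\lambda_k(\mu+c\omega)<x_k$ for some $k$, any $t\geq c$ strictly between these two numbers contradicts the previous sentence. So $\lambda_k(\mu+c\omega)\geq x_k$ for all $k\leq m$, and \eqref{comp} gives $\omega=0$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{seq}]
Claim \ref{strong} gives item (2). If $I=0$, then $M=\Sigma$ and $\mu_n\to\mu$ weakly. Each point then has a neighborhood $U$ with $\mu_n(U)\leq1/2$ for large $n$. For $u$ supported in $U$,
$$\D(u)\geq\lambda_1(\mu_n)\Big(\int u^2d\mu_n-\Big(\int u\,d\mu_n\Big)^2\Big)\geq\frac{\lambda_1(\mu_n)}2\int u^2d\mu_n.$$
Since $x_1>0$, \eqref{bound} holds with $Z=\emptyset$. Claim \ref{strong} with $\eta=1$ gives item (3).
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{dom}]
Let $K$ be the closure of the set of $x\in[0,\infty)^m$ such that, for some metric $h$ on $\B$, $x_k\leq\bar\lambda_k(h)$ for all $k$. It is compact. By Claim \ref{glue} applied to $\B$, it contains $\bar\lambda(h)$ for every metric $h$ on a union of bubbles.

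Suppose that some $x\in K$ is undominated for $(\Sigma,[g])$. After increasing its coordinates, we may assume $x=\lim\bar\lambda(h_n)$ for metrics $h_n$ on $\B$. Claim \ref{tree}, applied to $\B$, gives an $x$-optimal measure on a union of bubbles. This contradicts Corollary \ref{nobub}.

Hence $K$ is covered by the open sets $\{x:\gamma x_k<\bar\lambda_k(\tilde g)\ \forall k\}$, where $\gamma>1$ and $\tilde g\in[g]$. We take a finite subcover and the smallest $\gamma$ which appears in it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $I_F(\B)=F(x)$ for some $x\in K$. We have just seen that some $\tilde g\in[g]$ satisfies $\bar\lambda_k(\tilde g)>x_k$ for all $k$. By \eqref{S}, $I_F(\Sigma,[g])<I_F(\B)$.

Now let $x=\lim\bar\lambda(\mu_n)$, so that $F(x)=I_F(\Sigma,[g])$. By \eqref{S}, $x$ is undominated, and Proposition \ref{seq} applies. The limit satisfies $F(\bar\lambda(\mu))\leq F(x)$, so it is a minimizer by Claim \ref{glue}. Finally, $x_1=\dots=x_I=0$ gives $I_{F,a}\leq F(x)$ for $1\leq a\leq I$. Hence $a_F>I$.
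\end{proof}

\begin{rem}\label{noS}
If $a_F=1$, a regular minimizer on $\Sigma$ exists even without \eqref{S}. Indeed, among the minimum points of $F$ on the closure of $\{\bar\lambda(\tilde g):\tilde g\in[g]\}$, choose $x$ with $\sum_kx_k$ maximal. Then $x$ is undominated and $x_1>0$, so Proposition \ref{seq} applies with $I=0$.
\end{rem}

\end{document}
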